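\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Rb}{\overline{\mathbb{R}}{}^{d}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\id}{\operatorname{id}}

\begin{document}
\title[Differentiability of branched quasiregular maps]{On the differentiability of Zorich maps and other branched quasiregular maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
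A non-constant quasiregular map of class $C^{d/(d-2)}$ in dimension $d\geq3$ has no branch points. Bonk and Heinonen showed that this exponent is sharp for $d=3$, and Kaufman, Tyson and Wu did so for $d=4$. We prove that it is sharp in every dimension. In fact, for each $p<d/(d-2)$, every piecewise smooth quasiregular map, such as a Zorich map, becomes $C^p$ after a quasiconformal change of variable. The proof produces quasiconformal maps of $\R^d$ which turn an $m$-dimensional plane into a snowflake with any given exponent in $(m/d,1)$. This range is optimal.
\end{abstract}

\maketitle

\section{Introduction and main results}\label{sec:intro}

A continuous map $f$ from a domain in $\R^d$ to $\R^d$ is called \emph{quasiregular} if it belongs to $W^{1,d}_{\rm loc}$ and $\norm{Df}^d\leq KJ_f$ almost everywhere for some $K\geq1$. It is \emph{quasiconformal} if it is also injective. These notions extend to the sphere $\Rb=\R^d\cup\{\infty\}$; see \cite{Ri93,Va71} for the general theory. The \emph{branch set} $B_f$ is the set of points at which $f$ is not locally injective. By a theorem of Zorich \cite{Zo67}, branching cannot be avoided in higher dimensions.

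\begin{thmx}\label{thmA}
For $d\geq3$, a locally injective quasiregular map $\R^d\to\R^d$ is a homeomorphism of $\R^d$.
\end{thmx}

Zorich also constructed a branched substitute for the exponential function. One takes a bi-Lipschitz map $h$ of the cube $[-1,1]^{d-1}$ onto the upper unit hemisphere, for instance
\begin{equation}\label{eq:h}
h(x)=\frac{(x,1-\norm{x}_\infty)}{|(x,1-\norm{x}_\infty)|},
\end{equation}
puts $F(x,x_d)=e^{x_d}h(x)$, and extends $F$ by reflections to a quasiregular map $\R^d\to\R^d\setminus\{0\}$, called a \emph{Zorich map}. Bergweiler \cite{Be10} showed that for large $a$ the points not attracted to the attracting fixed point of $F-(0,\dots,0,a)$ form a union of curves, the \emph{hairs}. For exponential maps the hairs are $C^\infty$ by a result of Viana \cite{Vi88}, and Cui, Huang and Wang \cite{CHW26} recently showed that the non-trivial ones are not analytic. Comd\"uhr \cite{Co19} proved that the hairs of a Zorich map are $C^1$ away from their endpoints, provided that $h$ has a H\"older continuous derivative in the interior of the cube.

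Such an assumption cannot be made for $F$ on the whole space. The derivative of a quasiregular $C^1$ map vanishes on the branch set, and this is incompatible with $h$ being bi-Lipschitz. One may ask whether a better choice of coordinates removes this defect, and more generally how smooth a branched quasiregular map can be. The question whether it can be $C^1$ goes back to V\"ais\"al\"a \cite{Va80}. For non-integer $p>0$ we say that a map is of class $C^p$ if its derivatives of order $\lfloor p\rfloor$ are locally H\"older continuous with exponent $p-\lfloor p\rfloor$. The following upper bound comes from the work of Martio, Rickman and V\"ais\"al\"a \cite{MRV71}; see \cite{BH04,KTW05}.

\begin{thmx}\label{thmB}
For $d\geq3$, a non-constant quasiregular map of class $C^{d/(d-2)}$ has empty branch set.
\end{thmx}

The first smooth examples with branching are due to Bonk and Heinonen \cite{BH04}.

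\begin{thmx}\label{thmC}
For every $p<3$ there is a quasiregular map $\R^3\to\R^3$ of class $C^p$ with non-empty branch set.
\end{thmx}

Kaufman, Tyson and Wu \cite{KTW05} treated the other dimensions.

\begin{thmx}\label{thmD}
For every $p<2$ there is a quasiregular map $\R^4\to\R^4$ of class $C^p$ with non-empty branch set. For each $d\geq5$ there is such a map $\R^d\to\R^d$ of class $C^{1+\varepsilon(d)}$, for some $\varepsilon(d)>0$.
\end{thmx}

As far as we know, it has remained open for all $d\geq5$ whether the exponent in Theorem~\ref{thmB} is sharp. Our first result says that it is.

\begin{thm}\label{thm:main}
Let $d\geq3$, $k\geq2$ and $1<p<d/(d-2)$. Then there is a quasiregular map $f\colon\Rb\to\Rb$ of degree $k$ and of class $C^p$ with $f^{-1}(\infty)=\{\infty\}$. Its branch set is the image of a $(d-2)$-sphere under a quasiconformal homeomorphism of $\Rb$, and outside this set $f$ is a local $C^\infty$-diffeomorphism.
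\end{thm}

The same smoothness can be reached for much more general types of branching. We call a triangulation of $\R^d$ \emph{uniform} if the diameters of its $d$-simplices are bounded above and their inradii are bounded away from $0$. We call a non-constant quasiregular map $f\colon\R^d\to\R^d$ \emph{piecewise smooth} if there are a uniform triangulation and a constant $C$ such that the restriction of $f$ to each closed $d$-simplex is $C^2$ and satisfies $\norm{D^2f}\leq C\norm{Df}$. This includes the quasiregular maps which are affine on the simplices of a uniform triangulation. It also includes the Zorich map defined by \eqref{eq:h}, for which one takes the barycentric subdivision of the cubes $[-1,1]^d+2\Z^d$.

\begin{thm}\label{thm:pl}
Let $d\geq3$ and $1<p<d/(d-2)$, and let $f\colon\R^d\to\R^d$ be a piecewise smooth quasiregular map. Then there is a quasiconformal homeomorphism $G$ of $\R^d$, with $G-\id$ bounded, such that $f\circ G$ is of class $C^p$.
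\end{thm}

In particular, the Zorich map can be reparametrized to a quasiregular map $\R^d\to\R^d\setminus\{0\}$ of class $C^p$ whose modulus is comparable to $e^{x_d}$. By Theorems~\ref{thmA} and~\ref{thmB}, the range of $p$ is best possible for every $f$ which is not injective.

Both theorems are derived from the following one. We write $A\lesssim B$ if $A\leq CB$ for a constant $C$, and $A\asymp B$ if $A\lesssim B\lesssim A$.

\begin{thm}\label{thm:snow}
Let $1\leq m<d$ and $m/d<\alpha<1$. Let $E\subset\R^d$ be an $m$-dimensional plane or the $m$-skeleton of a uniform triangulation. Then there is a quasiconformal homeomorphism $g$ of $\R^d$ which is $C^\infty$ outside $E$ and satisfies
\[
\norm{Dg(z)}\asymp\dist(z,E)^{\alpha-1}\quad\text{for }z\notin E.
\]
If $E$ is a plane, then $|g(x)-g(x')|\asymp|x-x'|^\alpha$ for all $x,x'\in E$.
\end{thm}

Thus every locally integrable negative power of $\dist(\cdot,E)$ is comparable to the Jacobian of a quasiconformal map; compare the problem of David and Semmes \cite{DS90}. It also follows that, for $0<\alpha<1$, the snowflake $(\R^m,|x-x'|^\alpha)$ has a bi-Lipschitz embedding into $\R^d$ if and only if $d>m/\alpha$; see Section~\ref{sec:remarks}. Snowflake embeddings of optimal dimension for intervals go back to Assouad \cite{As83}. David and Toro \cite{DT99} constructed snowflakes of codimension one with $\alpha$ close to $1$, and these underlie the case $d\geq5$ of Theorem~\ref{thmD}.

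The idea of obtaining a smooth branched map by composing a winding map with the inverse of a snowflaking map is that of \cite{BH04,KTW05}. Our task is to reach exponents close to $m/d$. We fold a thin tube around $\R^m$ until it fills a definite part of a thick tube. Folding in one pair of directions at a time is a known way to pack thin boxes; see for example \cite{Gu07}. It causes a bounded distortion, which would accumulate under iteration. We remove this distortion after each folding by the corrugations of Nash \cite{Na54} and Kuiper \cite{Ku55}. The essential point is that the cost of this correction does not depend on how much we have folded, so that it disappears from the exponent in the limit.

\section{Preliminaries}\label{sec:prelim}

For a matrix $A$ we put $l(A)=\min_{|v|=1}|Av|$. We use the following standard facts; see \cite{Va71,Ri93}. Quasiconformal maps preserve null sets. Polyhedra of dimension less than $d$ are removable for homeomorphisms which are quasiconformal outside them. A sequence of $K$-quasiconformal homeomorphisms of $\R^d$ which fix a common open set pointwise has a subsequence converging locally uniformly to a $K$-quasiconformal homeomorphism. Finally, a quasiconformal homeomorphism $g$ of $\R^d$ satisfies
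\begin{equation}\label{eq:qs}
|g(a)-g(z)|\asymp|g(b)-g(z)|\quad\text{whenever }|a-z|=|b-z|.
\end{equation}

\begin{defn}[Type]
A map $g$ which is $C^\infty$ near $z$ has \emph{type $(\lambda,r)$ at $z$} if
\[
l(Dg(z))\gtrsim\lambda\quad\text{and}\quad\norm{D^\nu g(z)}\lesssim\lambda r^{1-\nu}\quad\text{for all }\nu\geq1.
\]
The constants may depend on $\nu$, but they are uniform over the points and maps under consideration.
\end{defn}

\begin{lem}\label{lem:type}
Let $g$ have type $(\lambda,r)$ at $z$. Then its local inverse has type $(1/\lambda,\lambda r)$ at $g(z)$. If $\tilde g$ has type $(\tilde\lambda,\tilde r)$ at $g(z)$ and $\lambda r\lesssim\tilde r$, then $\tilde g\circ g$ has type $(\lambda\tilde\lambda,r)$ at $z$.
\end{lem}

\begin{proof}
Take $r$, $\lambda r$ and $\tilde\lambda\lambda r$ as units of length at $z$, $g(z)$ and $\tilde g(g(z))$. Then both maps have type $(1,1)$, and the claims follow from the chain rule.
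\end{proof}

The next lemma explains how snowflaking produces smoothness.

\begin{lem}\label{lem:smooth}
Let $E\subset\R^d$ be a non-empty closed null set, let $\delta=\dist(\cdot,E)$ and let $0<\alpha<1$. Let $g$ be a quasiconformal homeomorphism of $\R^d$ which has type $(\delta(z)^{\alpha-1},\delta(z))$ at each $z\notin E$. Then
\begin{equation}\label{eq:dist}
\dist(g(z),g(E))\asymp\delta(z)^\alpha.
\end{equation}
Suppose also that $p=1/\alpha$ is not an integer. Let $f\colon\R^d\to\R^d$ be quasiregular and $C^\infty$ outside $E$, with $\norm{D^\nu f}\lesssim\delta^{1-\nu}$ on bounded sets for each $\nu\geq1$. Then $f\circ g^{-1}$ is of class $C^p$.
\end{lem}

\begin{proof}
The upper bound in \eqref{eq:dist} follows by integrating $\norm{Dg}$ along a shortest segment from $z$ to $E$. The preimage of a segment from $g(z)$ to $g(E)$ has to leave the ball $B(z,\delta(z)/2)$, in which $l(Dg)\gtrsim\delta(z)^{\alpha-1}$. This gives the lower bound.

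Put $u=f\circ g^{-1}$, $\Sigma=g(E)$ and $\ell=\dist(\cdot,\Sigma)$. By Lemma~\ref{lem:type} and the chain rule, for $w=g(z)\notin\Sigma$ in a bounded set we have
\begin{equation}\label{eq:Du}
\norm{D^\nu u(w)}\lesssim\delta(z)^{1-\alpha\nu}\asymp\ell(w)^{p-\nu}\quad\text{for }\nu\geq1.
\end{equation}
Let $N=\lfloor p\rfloor$. For $1\leq\nu\leq N$ we extend $D^\nu u$ continuously by $0$ on $\Sigma$. Since $u\in W^{1,d}_{\rm loc}$ and $\Sigma$ is a null set, the weak derivative of $u$ is continuous, so $u\in C^1$. For $1\leq\nu<N$, \eqref{eq:Du} shows that $D^\nu u$ is differentiable at the points of $\Sigma$, with derivative $0$. Hence $u\in C^N$. Finally,
\[
\norm{D^Nu(w)-D^Nu(w')}\lesssim|w-w'|^{p-N}.
\]
If $|w-w'|\geq\ell(w)/2$, this follows from \eqref{eq:Du} with $\nu=N$. Otherwise it follows from the mean value inequality and \eqref{eq:Du} with $\nu=N+1$.
\end{proof}

For the construction we write $\R^d=\R^m\times\R^n$ with $m,n\geq1$, and $z=(x,y)$. We consider the tubes
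\[
T(r)=\{(x,y):|y|\leq r\}
\]
and call $\R^m\times\{0\}$ their \emph{core}. We fix a smooth function $\chi\colon\R^n\to[0,1]$ which is supported in the unit ball and equals $1$ for $|y|\leq1/2$.

\begin{defn}[Bounded family, deformation]
A family of smooth functions is \emph{bounded} if for each $\nu\geq0$ their derivatives of order $\nu$ have a common bound. A \emph{deformation of $T(r)$} is the time-one map of a time-dependent vector field $(X_\tau)_{0\leq\tau\leq1}$ on $\R^d$, piecewise smooth in $\tau$, such that the $X_\tau$ are supported in $T(r)$ and form a bounded family. A family of deformations is \emph{bounded} if all the vector fields can be taken from one bounded family.
\end{defn}

A deformation of $T(r)$ is a sense-preserving diffeomorphism of $\R^d$ which is the identity outside $T(r)$. If $\Phi$ runs through a bounded family of deformations, then $\Phi-\id$ and $\Phi^{-1}-\id$ form bounded families of functions. Compositions of a fixed number of deformations from bounded families again form a bounded family, as one sees by concatenating the vector fields.

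By a \emph{metric} we mean a function $\gamma$ whose values are positive definite symmetric matrices. Its pull-back by a map $\Phi$ is $\Phi^*\gamma=D\Phi^T(\gamma\circ\Phi)D\Phi$. For $C\geq1$ let $\M(C)$ be the set of metrics $\gamma$ on $T(1)$ which satisfy $C^{-1}I\leq\gamma\leq CI$ and have Lipschitz constant at most $C$.

\section{Proof of Theorem \ref{thm:snow}}\label{sec:snow}

We will prove the following more precise statement.

\begin{thm}\label{thm:precise}
Let $m$, $\alpha$ and $E$ be as in Theorem~\ref{thm:snow}, and let $\delta=\dist(\cdot,E)$. Then there is a quasiconformal homeomorphism $g$ of $\R^d$ which has type $(\delta(z)^{\alpha-1},\delta(z))$ at each $z\notin E$. If $E$ is a skeleton, then $g-\id$ is bounded. If $E=\R^m\times\{0\}$, then $g(0)=0$ and $\iota\circ g\circ\iota$ has the same type as $g$, where $\iota(z)=z/|z|^2$.
\end{thm}

We begin with a single fold in the plane.

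\begin{lem}\label{lem:fold}
There is an absolute constant $C_0$ with the following property. For every $q\geq10$ there is a deformation $\sigma$ of the strip $\{|y|\leq10q\}\subset\R^2$ such that the map $H(x,y)=\sigma(x/q,y)$ satisfies
\[
C_0^{-1}\leq l(DH)\leq\norm{DH}\leq C_0\quad\text{and}\quad\norm{D^2H}\leq C_0\quad\text{for }|y|\leq1.
\]
\end{lem}

\begin{proof}
Take vertical segments of equal length, centred at the points of $10\Z\times\{0\}$. Join consecutive ones alternately at the top and at the bottom by copies of a fixed smooth U-turn, namely a slightly smoothed half circle of radius $5$. Choose the length of the segments so that one period of the resulting curve has length $20q$. Let $\Gamma$ be its parametrization by arc length, with $\Gamma(x+20q)=\Gamma(x)+(20,0)$, and let $\Gamma'^\perp$ be the left unit normal. The map
\[
H_0(x,y)=\Gamma(x)+y\,\Gamma'(x)^\perp,\qquad|y|\leq1,
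\]
is a sense-preserving embedding into $\{|y|<10q\}$. It satisfies the required estimates with a constant independent of $q$.

The map $(x,y)\mapsto H_0(qx,y)$ induces an embedding of $(\R/20\Z)\times[-1,1]$ into the open annulus $(\R/20\Z)\times(-10q,10q)$. This embedding is a tubular neighbourhood of a simple closed curve which winds once around the annulus in the positive direction. Hence it is smoothly isotopic to the inclusion. By the isotopy extension theorem \cite[Chapter~8]{Hi76}, it is the restriction of the time-one map of a compactly supported time-dependent vector field on the annulus. Lifting this field to the plane gives $\sigma$, and $H$ agrees with $H_0$ up to a translation for $|y|\leq1$.
\end{proof}

Next we expand a thin tube by a large factor $s$. The radius $\rho$ of the tube is as large as volume allows, that is, $s^d\rho^n\asymp1$.

\begin{lem}\label{lem:pack}
There are constants $c_1\in(0,1)$ and $C_1$, depending only on $m$ and $n$, with the following property. For $s\geq10^n$ and $\rho=c_1s^{-d/n}$ there is a deformation $S$ of $T(1)$ such that
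\[
C_1^{-1}s\leq l(DS)\leq\norm{DS}\leq C_1s\quad\text{and}\quad\norm{D^2S}\leq C_1s/\rho\quad\text{on }T(\rho).
\]
\end{lem}

\begin{proof}
Put $q=s^{1/n}$ and $w_i=(10q)^{i-m}/(2\sqrt n)$ for $0\leq i\leq m$. Let $\rho=w_0/s$; this has the stated form. The set $\Pi=\R^m\times[-w_m,w_m]^n$ is contained in $T(1/2)$.

For $1\leq i\leq m$ and $1\leq j\leq n$, let the map $w_{i-1}\sigma(\cdot/w_{i-1})$, with $\sigma$ from Lemma~\ref{lem:fold}, act on the coordinates $(x_i,y_j)$. Its vector field is supported in $\{|y_j|\leq w_i\}$, so its flow preserves $\Pi$. Multiplying the field by $\chi(y)$ therefore changes nothing on $\Pi$, and it yields a deformation $\sigma_{ij}$ of $T(1)$.

Let $L_i$ be the linear map which divides $x_i$ by $q$ and fixes the other coordinates, and put $H_{ij}=\sigma_{ij}\circ L_i$. On $\Pi\cap\{|y_j|\leq w_{i-1}\}$ we have
\begin{equation}\label{eq:Hij}
C_0^{-1}\leq l(DH_{ij})\leq\norm{DH_{ij}}\leq C_0\quad\text{and}\quad\norm{D^2H_{ij}}\leq C_0/w_0.
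\end{equation}
Moreover, $H_{ij}$ maps this set into $\{|y_j|\leq w_i\}$ without changing the other $y$-coordinates.

Let $S_0$ be the map $z\mapsto sz$ followed by all the $H_{ij}$, in the order of increasing $i$. Since $sT(\rho)\subset\R^m\times[-w_0,w_0]^n$, a point of $T(\rho)$ is, at each stage, in the set where \eqref{eq:Hij} holds. There are $mn$ stages and $s^2/w_0=s/\rho$. Hence $S_0$ satisfies the required estimates on $T(\rho)$.

Now we move all the linear factors of $S_0$ to the right. Each $x_i$ is divided by $q$ exactly $n$ times, so $S_0(x,y)=\tilde\sigma(x,sy)$. Here $\tilde\sigma$ is a composition of conjugates of the $\sigma_{ij}$ by linear maps acting only on $x$, and thus a deformation of $T(1)$. Since $s\rho\leq1/2$, the map $(x,y)\mapsto(x,sy)$ agrees on $T(\rho)$ with the time-one map of $\chi(y)(0,y\log s)$. Composing this deformation with $\tilde\sigma$ gives $S$.
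\end{proof}

The following lemma removes a bounded distortion. It is a uniform and ambient version of one stage of the Nash--Kuiper construction.

\begin{lem}\label{lem:nash}
For every $C\geq1$ there are $\lambda\geq1$, $\eta_0\in(0,1)$ and a bounded family of deformations of $T(1)$ with the following property. For each $\gamma\in\M(C)$ the family contains a map $\Psi$ such that the metric $z\mapsto\lambda^{-2}(\Psi^*\gamma)(\eta z)$ belongs to $\M(2)$ whenever $0<\eta\leq\eta_0$.
\end{lem}

\begin{proof}
If $\Psi$ is taken from a bounded family, then the metrics $\Psi^*\gamma$ have a common Lipschitz constant. So it suffices to achieve $\norm{\lambda^{-2}\Psi^*\gamma-I}\leq1/4$ on the core.

We extend $\gamma$ to $\R^d$ by the nearest point projection onto $T(1)$ and mollify at a small scale depending only on $C$. This changes $\gamma$ on $T(1)$ by a factor between $0.99$ and $1.01$, in the sense of quadratic forms. Such inequalities are preserved by pull-backs. We may therefore assume that $\gamma$ runs through a bounded family of smooth metrics on $\R^d$ with $C^{-1}I\leq\gamma\leq CI$, and it suffices to achieve
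\begin{equation}\label{eq:goal}
\norm{\lambda^{-2}\Psi^*\gamma-I}\leq1/10\quad\text{on the core.}
\end{equation}

We describe two operations. Each applies to any bounded, uniformly positive definite family of metrics and produces a bounded family of deformations. The pulled-back metrics then again form a bounded, uniformly positive definite family. We write $\gamma_T(x)$ for the restriction of the form $\gamma(x,0)$ to $\R^m$.

\smallskip
\noindent\textbf{1. Adjusting the normal directions.}
Given $\mu>0$, we find $\Psi$ such that $\Psi^*\gamma=\gamma_T\oplus\mu^2I$ on the core. The Gram--Schmidt process gives an upper triangular matrix $A(x)$ with positive diagonal, which is the identity on $\R^m$ and satisfies
\[
A(x)^T\gamma(x,0)A(x)=\gamma_T(x)\oplus\mu^2I.
\]
The matrices $A_\tau=(1-\tau)I+\tau A$ are uniformly invertible for $0\leq\tau\leq1$. The field
\[
X_\tau(x,y)=\chi(y)\,(A(x)-I)A_\tau(x)^{-1}\binom{0}{y}
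\]
vanishes on the core, and its derivative there is $(A-I)A_\tau^{-1}$. So its flow fixes the core pointwise and has derivative $A_\tau$ there. We take $\Psi$ to be the time-one map.

\smallskip
\noindent\textbf{2. Corrugating.}
Suppose that $\gamma=\gamma_T\oplus I$ on the core. Let $\xi\in\R^m\setminus\{0\}$ and $\varepsilon>0$, and let $a$ run through a bounded family of functions on $\R^m$ with a positive lower bound. We find $\Psi$ such that
\begin{equation}\label{eq:corr}
\norm{(\Psi^*\gamma)_T-\gamma_T-a^2\xi\xi^T}\leq\varepsilon.
\end{equation}
Define $b(x)>0$ and $\zeta(x)\in\R^m$ by $\gamma_T\zeta=b^2\xi$ and $\xi\cdot\zeta=1$. There is a unique $\kappa(x)>0$ for which one period of the plane curve $v\mapsto(bv,\kappa\sin v)$ has length $2\pi\sqrt{a^2+b^2}$. Let $v=v(x,u)$, with $v(x,0)=0$, be the increasing change of parameter for which this curve has constant speed $\sqrt{a^2+b^2}$. Then $v-u$ is $2\pi$-periodic in $u$, and $v_u=\partial v/\partial u$ satisfies
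\begin{equation}\label{eq:speed}
(b^2+\kappa^2\cos^2v)\,v_u^2=a^2+b^2.
\end{equation}
The pair $(a,b)$ stays in a compact subset of $(0,\infty)^2$, on which $\kappa$ and $v$ depend smoothly on it. Hence $\kappa$ and $v-u$ form bounded families, and $v_u$ has a positive lower bound.

Fix a unit vector $e\in\R^n$. For a large number $N$ we substitute $u=N\xi\cdot x$ and put
\[
P_\tau(x)=x+\frac{\tau}{N}(v-u)\zeta,\qquad R(x)=\frac{\kappa\sin v}{N}\,e.
\]
The derivative of the map $x\mapsto(P_1(x),R(x))$ sends a unit vector $w\in\R^m$ to
\[
\big(w+(v_u-1)(\xi\cdot w)\zeta,\ \kappa v_u\cos v\,(\xi\cdot w)e\big)+O(1/N).
\]
At the image point the metric is $\gamma_T(x)\oplus I+O(1/N)$. By \eqref{eq:speed}, the squared length of this vector is therefore
\[
w\cdot\gamma_Tw+a^2(\xi\cdot w)^2+O(1/N).
\]
The error terms are uniform over the family. So \eqref{eq:corr} holds for a sufficiently large fixed $N$, provided that $\Psi(x,0)=(P_1(x),R(x))$.

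It remains to find such a deformation. We have $\det DP_\tau=1+\tau(v_u-1)+O(1/N)$, which has a positive lower bound for $0\leq\tau\leq1$ and large $N$. As $P_\tau-\id$ is bounded, $P_\tau$ is a proper local diffeomorphism and hence a diffeomorphism of $\R^m$. For fixed $N$ the maps $P_\tau-\id$ and $P_\tau^{-1}-\id$ form bounded families. We may also assume that $|R|\leq1/2$. Then we can take for $\Psi$ the time-one map of the first of the fields
\[
\chi(y)\big((\partial_\tau P_\tau)(P_\tau^{-1}(x)),\,0\big)\qquad\text{and}\qquad\chi(y)\big(0,\,R(P_1^{-1}(x))\big),
\]
followed by the time-one map of the second.

\smallskip
\noindent\textbf{3. Conclusion.}
Put $\lambda^2=2Cm$. Let $\gamma_{ij}(x)$ be the entries of $\gamma_T(x)$ and $e_1,\dots,e_m$ the standard basis of $\R^m$. Then
\[
\lambda^2I-\gamma_T=\sum_i(2C-\gamma_{ii})\,e_ie_i^T+\sum_{i<j}\sum_{\pm}\Big(C\mp\frac{\gamma_{ij}}{2}\Big)(e_i\pm e_j)(e_i\pm e_j)^T.
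\]
This is a sum of $m^2$ terms of the form $a^2\xi\xi^T$ with $a^2\geq C/2$. For each of them in turn we apply the first operation with $\mu=1$ and then the second with $\varepsilon=1/(10m^2)$, always to the metric produced by the preceding step. Finally we apply the first operation with $\mu=\lambda$. The composition of these deformations satisfies \eqref{eq:goal}.
\end{proof}

From now on $\alpha\in(m/d,1)$ is fixed, and constants may depend on it. We alternate between the last two lemmas.

\begin{lem}\label{lem:seq}
There are $\theta\in(0,1/10)$ and a bounded family $(\Phi_k)_{k\geq0}$ of deformations of $T(1)$ with the following property. Put $\varphi_k(z)=\theta^k\Phi_k(\theta^{-k}z)$. Then for $0\leq j\leq k$ the map $\varphi_j\circ\dots\circ\varphi_{k-1}$ has type $(\theta^{(\alpha-1)(k-j)},\theta^k)$ at each point of $T(\theta^k)$, with constants independent of $j$ and $k$.
\end{lem}

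\begin{proof}
Let $s$, $\rho$ and $S$ be as in Lemma~\ref{lem:pack}, and let $\gamma\in\M(2)$. The map $z\mapsto S(\rho z)$ takes $T(1)$ into itself. On $T(1)$ it has derivative comparable to $s\rho\leq1$ in all directions and second derivative $O(s\rho)$. Hence
\[
\hat\gamma=(s\rho)^{-2}\big(S(\rho\,\cdot)\big)^*\gamma
\]
belongs to $\M(C)$, where $C$ depends only on $m$ and $n$, \emph{and not on $s$}. Let $\lambda$ and $\eta_0$ be given by Lemma~\ref{lem:nash} for this $C$, and define $\theta$ by
\[
\theta^{\alpha-1}=\lambda s.
\]
Since $\alpha>m/d$, we have $1/(1-\alpha)>d/n$. Thus $\theta/\rho\to0$ as $s\to\infty$. We now fix $s$ so large that $\theta/\rho\leq\eta_0$ and $\theta<1/10$.

Let $\Psi$ be the deformation provided by Lemma~\ref{lem:nash} for $\hat\gamma$, and put $\Phi(z)=S(\rho\Psi(z/\rho))$. As $\gamma$ varies, $\Phi$ stays in a bounded family of deformations of $T(1)$. The metric $\gamma'=\theta^{-2\alpha}(\Phi(\theta\,\cdot))^*\gamma$ is given by
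\[
\gamma'(z)=\theta^{-2\alpha}s^2\theta^2\,(\Psi^*\hat\gamma)(\theta z/\rho)=\lambda^{-2}(\Psi^*\hat\gamma)(\theta z/\rho).
\]
So $\gamma'\in\M(2)$, and the procedure can be repeated.

Starting with $\gamma_0=I$, we obtain deformations $\Phi_k$ and metrics $\gamma_k\in\M(2)$ such that the maps $u_k(z)=\Phi_k(\theta z)$, which take $T(1)$ into itself, satisfy $u_k^*\gamma_k=\theta^{2\alpha}\gamma_{k+1}$. Put $U_{jk}=u_j\circ\dots\circ u_{k-1}$ and $U_{kk}=\id$. Then $U_{jk}^*\gamma_j=\theta^{2\alpha(k-j)}\gamma_k$, and so
\begin{equation}\label{eq:block}
\tfrac12\theta^{\alpha(k-j)}\leq l(DU_{jk})\leq\norm{DU_{jk}}\leq2\theta^{\alpha(k-j)}\quad\text{on }T(1).
\end{equation}

We show by induction on $\nu$ that $\norm{D^\nu U_{jk}}\lesssim\theta^{\alpha(k-j)}$ on $T(1)$. For $\nu\geq2$ the chain rule gives
\[
D^\nu U_{ik}=(Du_i\circ U_{i+1,k})\,D^\nu U_{i+1,k}+R_i.
\]
Each term of $R_i$ is a product of a derivative of $u_i$ with at least two derivatives of $U_{i+1,k}$ of order less than $\nu$. Thus $\norm{R_i}\lesssim\theta^{2\alpha(k-i)}$ by the induction hypothesis. Solving the recursion and using \eqref{eq:block}, we obtain
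\[
\norm{D^\nu U_{jk}}=\Big\lVert\sum_{i=j}^{k-1}(DU_{ji}\circ U_{ik})R_i\Big\rVert\lesssim\sum_{i=j}^{k-1}\theta^{\alpha(i-j)+2\alpha(k-i)}\lesssim\theta^{\alpha(k-j)}.
\]
Since $\varphi_j\circ\dots\circ\varphi_{k-1}(z)=\theta^jU_{jk}(\theta^{-k}z)$, the lemma follows.
\end{proof}

We now pass to the infinite composition, and at the same time localize it.

\begin{lem}\label{lem:local}
Let $0<\varepsilon\leq1/2$ and let $t\colon\R^m\to[0,\infty)$ be $1$-Lipschitz. Then there is a quasiconformal homeomorphism $g$ of $\R^d$ such that
\begin{itemize}
\item[(i)] $g$ is the identity outside $V=\{(x,y):|y|<\varepsilon t(x)\}$;
\item[(ii)] $|g(z)-z|\leq\varepsilon t(x)$ for all $z=(x,y)$;
\item[(iii)] $g$ has type $\big((1+t(x)/|y|)^{1-\alpha},|y|\big)$ at each $z=(x,y)$ with $y\neq0$.
\end{itemize}
The dilatation of $g$ and the constants in \textup{(iii)} do not depend on $t$.
\end{lem}

\begin{proof}
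Assume first that $t$ is bounded. The statement is invariant under scaling, so we may assume that $t\leq1$. Let $B\geq1$ be a bound for the lengths of the vector fields which generate the $\Phi_k$, and put $A=B/(\varepsilon\theta)$. The functions $t_k(x)=\theta^{-k}t(\theta^kx)$ are $1$-Lipschitz. Hence there is a bounded family of functions $\chi_k\colon\R^m\to[0,1]$, with bounds independent of $t$, such that $\chi_k=0$ where $t_k\leq A$ and $\chi_k=1$ where $t_k\geq2A$.

We multiply the vector field of $\Phi_k$ by $\chi_k(x)$, denote the new time-one map by $\tilde\Phi_k$, and put $\psi_k(z)=\theta^k\tilde\Phi_k(\theta^{-k}z)$. Then $\psi_k$ has type $(1,\theta^k)$ everywhere and moves points by at most $B\theta^k$. It is the identity where $|y|>\theta^k$ or $t(x)<A\theta^k$, and in particular outside $V$. It agrees with $\varphi_k$ where $t(x)\geq3A\theta^k$. We consider the diffeomorphisms
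\[
g_N=\psi_0\circ\psi_1\circ\dots\circ\psi_N.
\]

Let $z=(x,y)$ with $y\neq0$. If $t(x)=0$, then all $g_N$ are the identity near $z$. Otherwise define $j\geq1$ and $k\in\Z$ by
\[
4A\theta^j\leq t(x)<4A\theta^{j-1}\quad\text{and}\quad\theta^{k+1}<|y|\leq\theta^k.
\]
The maps $\psi_i$ with $i\geq j$ together move a point by at most $2B\theta^j$. So during their application we have $t>3A\theta^j$, and they act as the $\varphi_i$. After the application of $\psi_{j-1}$ we have $t<6A\theta^{j-1}<A\theta^{j-2}$, so the remaining maps act as the identity. The maps $\psi_i$ with $i>k$ are also the identity near $z$. With $k'=\min\{k,N\}$ we thus have, near $z$,
\[
g_N=\begin{cases}\psi_{j-1}\circ(\varphi_j\circ\dots\circ\varphi_{k'-1})\circ\varphi_{k'}&\text{if }k'\geq j,\\ \psi_{j-1}&\text{if }k'=j-1,\\ \id&\text{if }k'<j-1.\end{cases}
\]
In the first case $\varphi_{k'}(z)\in T(\theta^{k'})$, so by Lemmas~\ref{lem:seq} and~\ref{lem:type} the map $g_N$ has type $(\theta^{(\alpha-1)(k'-j)},\theta^{k'})$ at $z$. In the other two cases it has type $(1,\theta^{k'})$.

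In particular, the $g_N$ are uniformly quasiconformal. Since $\theta^j\asymp t(x)$ and $\theta^k\asymp|y|$, they satisfy (iii) at $z$ as soon as $N\geq k$. Moreover,
\[
|g_N(z)-z|\leq2B\theta^{j-1}\leq\varepsilon t(x).
\]
Near each point off the core the sequence $(g_N)$ is eventually constant. It therefore converges to a quasiconformal homeomorphism $g$ with the properties (i)--(iii).

If $t$ is unbounded, we apply what we have proved to $\min\{t,N\}$ and let $N\to\infty$. The estimates are uniform, so a subsequence converges locally uniformly, and with all derivatives off the core, to a map with the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:precise}]
\textbf{1. The case of a plane.}
We may assume that $E=\R^m\times\{0\}$. Let $g_1$ be given by Lemma~\ref{lem:local} with $t(x)=|x|$ and $\varepsilon=1/2$. Then $|g_1(z)|\asymp|z|$, and $g_1$ has type $((|z|/|y|)^{1-\alpha},|y|)$ at $z$. The quasiconformal map $g_0(z)=|z|^{\alpha-1}z$ has type $(|z|^{\alpha-1},|z|)$. By Lemma~\ref{lem:type}, $g=g_0\circ g_1$ has type $(|y|^{\alpha-1},|y|)$.

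The inversion $\iota$ has type $(|z|^{-2},|z|)$, preserves $|z|/|y|$ and commutes with $g_0$. By Lemma~\ref{lem:type} again, $\iota\circ g_1\circ\iota$ has the same type as $g_1$. Hence $\iota\circ g\circ\iota$ has the same type as $g$.

\smallskip
\noindent\textbf{2. The case of a skeleton.}
Let $E_j$ be the $j$-skeleton and $\delta_j=\dist(\cdot,E_j)$. These functions are bounded, and we put $\delta_{-1}=1$. There is a constant $c\in(0,1)$ such that for every simplex $\Delta$ of positive dimension, and every simplex $\Delta'$ not containing $\Delta$,
\begin{equation}\label{eq:sep}
\dist(x,\Delta')\geq c\dist(x,\partial\Delta)\quad\text{for }x\in\Delta.
\end{equation}
Indeed, take a vertex of $\Delta$ which is not in $\Delta'$. Its barycentric coordinate is a uniformly Lipschitz function on $\R^d$. It vanishes on $\Delta'$ and is at least $\dist(x,\partial\Delta)/\operatorname{diam}\Delta$ at $x$.

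For $0\leq j\leq m$ we construct a quasiconformal homeomorphism $g_j$ such that
\begin{equation}\label{eq:gj}
g_j\text{ has type }\big((\delta_{j-1}(z)/\delta_j(z))^{1-\alpha},\delta_j(z)\big)\text{ at each }z\notin E_j
\end{equation}
and $|g_j(z)-z|\leq\delta_{j-1}(z)/2$. For $g_0$ we use the same smooth radial map in small disjoint balls around the vertices. In coordinates centred at the vertex it equals $|z|^{\alpha-1}z$ near $0$, and it is the identity outside the ball.

Let $j\geq1$. For each $j$-simplex $\Delta$ choose Euclidean coordinates with $\Delta\subset\R^j\times\{0\}$. We apply Lemma~\ref{lem:local} with $j$ in place of $m$, with $t(x)=\dist(x,\R^j\setminus\Delta)$ and with $\varepsilon=c/4$. This is possible since $\alpha>j/d$, and it gives a set $V_\Delta$ and a map $g_\Delta$. By \eqref{eq:sep}, for $z=(x,y)\in\overline{V_\Delta}\setminus\partial\Delta$ the unique nearest $j$-simplex is $\Delta$, and
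\[
\delta_j(z)=|y|,\qquad\tfrac34c\,t(x)\leq\delta_{j-1}(z)\leq2t(x).
\]
In particular, the sets $\overline{V_\Delta}\setminus\partial\Delta$ are pairwise disjoint. Let $g_j$ be $g_\Delta$ on $V_\Delta$ and the identity outside these sets. Then $g_j$ has the required properties on each $\overline{V_\Delta}$. If $z$ lies in none of the $V_\Delta$, then by considering a nearest point of $E_j$ we see that $\delta_{j-1}(z)\leq(1+1/\varepsilon)\delta_j(z)$. So \eqref{eq:gj} holds everywhere.

Put $g=g_0\circ g_1\circ\dots\circ g_m$. Then $g-\id$ is bounded. For $0\leq i<j$ we have $\delta_i\geq\delta_{j-1}$ and hence $\delta_i\circ g_j\asymp\delta_i$. Using \eqref{eq:gj} and Lemma~\ref{lem:type}, we find by descending induction on $j$ that $g_j\circ\dots\circ g_m$ has type $((\delta_{j-1}/\delta_m)^{1-\alpha},\delta_m)$ outside $E_m$. The hypothesis of Lemma~\ref{lem:type} holds at each step, because $(\delta_{j-1}/\delta_m)^{1-\alpha}\delta_m\leq\delta_{j-1}$ for $j\geq1$. The case $j=0$ is the assertion.
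\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:snow}]
It remains to prove the last statement, for $E=\R^m\times\{0\}$. Let $x,x'\in\R^m$ and choose $y$ with $|y|=|x-x'|$. By \eqref{eq:dist} and by integration along the segment from $(x,0)$ to $(x,y)$, we have $|g(x,y)-g(x,0)|\asymp|y|^\alpha$. Now \eqref{eq:qs} gives $|g(x',0)-g(x,0)|\asymp|x-x'|^\alpha$.
\end{proof}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:pl}}\label{sec:proofs}

After increasing $p$ slightly, we may assume that it is not an integer. We put $m=d-2$ and $\alpha=1/p$, so that $m/d<\alpha<1$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Identify $\R^d$ with $\R^{d-2}\times\mathbb{C}$ and consider the winding map
\[
W(x,re^{i\vartheta})=(x,re^{ik\vartheta}).
\]
It extends to a quasiregular self-map of $\Rb$ of degree $k$ with branch set $E\cup\{\infty\}$, where $E=\R^{d-2}\times\{0\}$. Outside this set it is a local diffeomorphism, and $\norm{D^\nu W(x,y)}\lesssim|y|^{1-\nu}$ by homogeneity.

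Let $g$ be given by Theorem~\ref{thm:precise} and put $f=W\circ g^{-1}$. By Lemma~\ref{lem:smooth}, $f$ is of class $C^p$ on $\R^d$. Since $W$ commutes with $\iota$, we have $\iota\circ f\circ\iota=W\circ(\iota\circ g\circ\iota)^{-1}$. So the same lemma shows that $f$ is of class $C^p$ near $\infty$. The branch set of $f$ is $g(E)\cup\{\infty\}$, and the other assertions are clear.
\end{proof}

For Theorem~\ref{thm:pl} we first smooth the given map across the faces of codimension one.

\begin{lem}\label{lem:moll}
Let $f$ be a piecewise smooth quasiregular map, let $E$ be the $(d-2)$-skeleton of the corresponding triangulation, and let $\delta=\dist(\cdot,E)$. Then there is a quasiconformal homeomorphism $\phi$ of $\R^d$ with $|\phi(z)-z|\leq\delta(z)/2$ such that $\tilde f=f\circ\phi$ is $C^\infty$ outside $E$ and $\norm{D^\nu\tilde f}\lesssim\delta^{1-\nu}$ on bounded sets for each $\nu\geq1$.
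\end{lem}

\begin{proof}
A non-constant quasiregular map is not constant on any open set. So the inequality $\norm{D^2f}\leq C\norm{Df}$ shows that $\norm{Df}$ is positive on each closed $d$-simplex and varies there by a uniformly bounded factor. By quasiregularity, $J_f\asymp\norm{Df}^d$ there.

Let $c_0>0$ be small and, for $z\notin E$, put $B_z=B(z,c_0\delta(z))$. By \eqref{eq:sep}, $B_z$ meets at most one $(d-1)$-simplex. If it meets one, let $A_1$ and $A_2$ be the two one-sided derivatives of $f$ at a point of the intersection. Otherwise let $A_1=A_2=Df(z)$. Put $\mu=\norm{A_1}$.

The matrices $A_1$ and $A_2$ agree on a hyperplane. Hence $\norm{A_2}\asymp\mu$, and the determinant is an affine function on the segment between them. So every $A$ on this segment has $\det A\asymp\mu^d$ and $l(A)\asymp\norm{A}\asymp\mu$. On $B_z$ the derivative $Df$ is within $O(c_0\mu)$ of $A_1$ or $A_2$. If $c_0$ is small enough, then all averages of values of $Df$ on $B_z$ satisfy the same estimates as $A$. Averaging along segments, we obtain
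\begin{equation}\label{eq:bilip}
|f(a)-f(b)|\asymp\mu|a-b|\quad\text{for }a,b\in B_z.
\end{equation}
In particular, $f(B_z)$ contains a ball around $f(z)$ of radius comparable to $\mu\delta(z)$.

Let $\varrho$ be a regularized distance to $E$, that is, a smooth function on $\R^d\setminus E$ with $\varrho\asymp\delta$ and $\norm{D^\nu\varrho}\lesssim\delta^{1-\nu}$; see \cite[Chapter~VI, \S2]{St70}. Let $\omega\geq0$ be a smooth function with integral $1$ supported in the unit ball. For small $\varepsilon>0$ and $z\notin E$ put
\[
\tilde f(z)=\int f(z+\varepsilon\varrho(z)w)\,\omega(w)\,dw.
\]
Then $|\tilde f(z)-f(z)|\lesssim\varepsilon\mu\delta(z)$, and $D\tilde f(z)$ is within $O(\varepsilon\mu)$ of an average of values of $Df$ on $B_z$. For small $\varepsilon$ we therefore have $\det D\tilde f(z)>0$ and $l(D\tilde f(z))\asymp\norm{D\tilde f(z)}\asymp\mu$. Moreover, there is a unique $\phi(z)\in B_z$ with $f(\phi(z))=\tilde f(z)$, and $|\phi(z)-z|\lesssim\varepsilon\delta(z)$. We fix $\varepsilon$ so small that $|\phi(z)-z|\leq c_0\delta(z)/2$.

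Near $z$ we have $\phi=(f|_{B_z})^{-1}\circ\tilde f$. So $\phi$ is a sense-preserving local homeomorphism of $\R^d\setminus E$ into itself, and it is locally bi-Lipschitz with a uniform constant. The linear homotopy joins $\phi$ to the identity through proper self-maps of the connected set $\R^d\setminus E$. Hence $\phi$ has degree one and is a homeomorphism of this set. Extended by the identity on $E$, it is a quasiconformal homeomorphism of $\R^d$.

Finally, subtract the constant $f(z_0)$ from $f$, substitute $v=z+\varepsilon\varrho(z)w$ in the integral, and differentiate the kernel at $z=z_0$. By \eqref{eq:bilip} this gives $\norm{D^\nu\tilde f(z_0)}\lesssim\mu\delta(z_0)^{1-\nu}$. Since $\mu$ is bounded on bounded sets, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pl}]
Let $E$ and $\phi$ be as in Lemma~\ref{lem:moll}, and let $g$ be given by Theorem~\ref{thm:precise} for this skeleton. Put $G=\phi\circ g^{-1}$. Then $G$ is quasiconformal and $G-\id$ is bounded. By Lemma~\ref{lem:smooth}, $f\circ G=\tilde f\circ g^{-1}$ is of class $C^p$.
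\end{proof}

\section{Remarks}\label{sec:remarks}

A quasiregular self-map of $\Rb$ is \emph{uniformly quasiregular} if its iterates have a common bound on their dilatation. The conformal trap of Iwaniec and Martin \cite{IM96}, in the form used by Martin and Peltonen \cite{MP10}, shows that this dynamical requirement costs no smoothness.

\begin{cor}
For $d\geq3$, $k\geq2$ and $1<p<d/(d-2)$ there is a uniformly quasiregular self-map of $\Rb$ of degree $k$ and of class $C^p$.
\end{cor}

\begin{proof}
Let $f$ be as in Theorem~\ref{thm:main}. Choose $b\notin f(B_f)$, with preimages $a_1,\dots,a_k$, and a point $a_0\notin B_f$ with $f(a_0)\neq b$. By the disc theorem \cite[Chapter~8]{Hi76}, after precomposing $f$ with a $C^\infty$-diffeomorphism fixing these points, we may assume that $f$ is a M\"obius map near each of $a_0,\dots,a_k$. Choose small balls $D$ around $a_0$ and $D'$ around $b$ such that $f(D)\cap D'=\emptyset$ and $f$ is conformal on $D\cup f^{-1}(D')$. Let $M$ be a sense-preserving M\"obius map which takes the complement of $D'$ into $D$. Then $M\circ f$ maps the complement of $f^{-1}(D')$, and in particular $D$, into $D$. So each orbit contains at most one point at which $M\circ f$ is not conformal.
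\end{proof}

The condition $\alpha>m/d$ in Theorem~\ref{thm:snow} is necessary even for the existence of a map $g\colon\R^m\to\R^d$ with $|g(x)-g(x')|\asymp|x-x'|^\alpha$. The image of such a map is closed and has positive $(m/\alpha)$-dimensional Hausdorff measure, so $\alpha\geq m/d$. If $\alpha=m/d$, then the image has a Lebesgue density point. Rescaling there and passing to a limit would give a homeomorphism of $\R^m$ onto $\R^d$, which is impossible.

For non-integer $p$, the branch set of the map constructed for Theorem~\ref{thm:main} has Hausdorff dimension $(d-2)p$, which tends to $d$ as $p\to d/(d-2)$. Bonk and Heinonen \cite{BH04} showed that the dimension of a branch set is bounded away from $d$ in terms of the dilatation. So the dilatation of our maps necessarily tends to infinity in this limit. We do not know whether Theorem~\ref{thm:pl} holds for all quasiregular maps, without the assumption of piecewise smoothness.

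\begin{thebibliography}{MRV71}

\bibitem[As83]{As83} P.~Assouad, \emph{Plongements lipschitziens dans $\R^n$}, Bull. Soc. Math. France 111 (1983), 429--448.

\bibitem[Be10]{Be10} W.~Bergweiler, \emph{Karpi\'nska's paradox in dimension 3}, Duke Math. J. 154 (2010), 599--630.

\bibitem[BH04]{BH04} M.~Bonk and J.~Heinonen, \emph{Smooth quasiregular mappings with branching}, Publ. Math. Inst. Hautes \'Etudes Sci. 100 (2004), 153--170.

\bibitem[Co19]{Co19} P.~Comd\"uhr, \emph{On the differentiability of hairs for Zorich maps}, Ergodic Theory Dynam. Systems 39 (2019), 1824--1842.

\bibitem[CHW26]{CHW26} W.~Cui, J.~Huang and L.~Wang, \emph{Non-analyticity of hairs of exponential maps}, arXiv:2609.32703.

\bibitem[DS90]{DS90} G.~David and S.~Semmes, \emph{Strong $A_\infty$ weights, Sobolev inequalities and quasiconformal mappings}, in: Analysis and Partial Differential Equations, Dekker, New York, 1990, 101--111.

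\bibitem[DT99]{DT99} G.~David and T.~Toro, \emph{Reifenberg flat metric spaces, snowballs, and embeddings}, Math. Ann. 315 (1999), 641--710.

\bibitem[Gu07]{Gu07} L.~Guth, \emph{The width-volume inequality}, Geom. Funct. Anal. 17 (2007), 1139--1179.

\bibitem[Hi76]{Hi76} M.~W. Hirsch, \emph{Differential Topology}, Springer, New York, 1976.

\bibitem[IM96]{IM96} T.~Iwaniec and G.~Martin, \emph{Quasiregular semigroups}, Ann. Acad. Sci. Fenn. Math. 21 (1996), 241--254.

\bibitem[KTW05]{KTW05} R.~Kaufman, J.~T. Tyson and J.-M. Wu, \emph{Smooth quasiregular maps with branching in $\R^n$}, Publ. Math. Inst. Hautes \'Etudes Sci. 101 (2005), 209--241.

\bibitem[Ku55]{Ku55} N.~H. Kuiper, \emph{On $C^1$-isometric imbeddings. I, II}, Indag. Math. 17 (1955), 545--556, 683--689.

\bibitem[MP10]{MP10} G.~Martin and K.~Peltonen, \emph{Sto\"ilow factorization for quasiregular mappings in all dimensions}, Proc. Amer. Math. Soc. 138 (2010), 147--151.

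\bibitem[MRV71]{MRV71} O.~Martio, S.~Rickman and J.~V\"ais\"al\"a, \emph{Topological and metric properties of quasiregular mappings}, Ann. Acad. Sci. Fenn. Ser. A I 488 (1971).

\bibitem[Na54]{Na54} J.~Nash, \emph{$C^1$ isometric imbeddings}, Ann. of Math. (2) 60 (1954), 383--396.

\bibitem[Ri93]{Ri93} S.~Rickman, \emph{Quasiregular Mappings}, Springer, Berlin, 1993.

\bibitem[St70]{St70} E.~M. Stein, \emph{Singular Integrals and Differentiability Properties of Functions}, Princeton University Press, 1970.

\bibitem[V\"a71]{Va71} J.~V\"ais\"al\"a, \emph{Lectures on $n$-Dimensional Quasiconformal Mappings}, Lecture Notes in Math. 229, Springer, Berlin, 1971.

\bibitem[V\"a80]{Va80} J.~V\"ais\"al\"a, \emph{A survey of quasiregular maps in $\R^n$}, in: Proceedings of the International Congress of Mathematicians (Helsinki, 1978), Acad. Sci. Fennica, Helsinki, 1980, 685--691.

\bibitem[Vi88]{Vi88} M.~Viana da Silva, \emph{The differentiability of the hairs of $\exp(Z)$}, Proc. Amer. Math. Soc. 103 (1988), 1179--1184.

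\bibitem[Zo67]{Zo67} V.~A. Zorich, \emph{A theorem of M.~A. Lavrent'ev on quasiconformal space maps}, Mat. Sb. 74 (1967), 417--433.

\end{thebibliography}
\end{document}
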